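# Rigidity of Gagliardo–Nirenberg critical points for all subcritical exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** Catino, Monticelli and Roncoroni proved that a complete noncompact manifold with Ric ≥ 0 is Euclidean if it carries a positive critical point of a Del Pino–Dolbeault quotient. These quotients form a one-parameter family with explicit extremals. We classify the nonnegative critical points of every quotient $\|\nabla u\|_p^\theta\|u\|_q^{1-\theta}/\|u\|_s$ with $1<p<\infty$ and $0<q<s<p^*$, and of the $L^p$ logarithmic Sobolev functional. The proof rests on a sharp pointwise comparison of every nonnegative solution with the Euclidean ground state, and on a sharp Pohozaev inequality under Ric ≥ 0.

## 1. Introduction

Throughout, $(M,g)$ is a complete connected Riemannian manifold without boundary, possibly compact, with dimension $n\ge2$ and $\mathrm{Ric}\ge0$. Let $1<p<\infty$ and $p'=p/(p-1)$. If $p<n$, put
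$$p^*=\frac{np}{n-p},\qquad p_*=\frac{(n-1)p}{n-p}.$$
If $p\ge n$, put $p^*=p_*=\infty$. For $0<q<s<p^*$ the Gagliardo–Nirenberg quotient is
$$\mathscr G[u]=\frac{\|\nabla u\|_p^{\theta}\,\|u\|_q^{1-\theta}}{\|u\|_s},\qquad \frac1s=\theta\Big(\frac1p-\frac1n\Big)+\frac{1-\theta}q .$$
In the limiting case $q=s=p$ it is replaced by the logarithmic Sobolev functional
$$\mathscr L[u]=\frac np\log\frac{\int|\nabla u|^p}{\int u^p}-\frac{\int u^p\log u^p}{\int u^p}+\log\int u^p .$$

A *critical point* is a nonconstant function $0\le u\in C^1(M)$ for which the integrals involved converge absolutely and the first variation vanishes in all directions in $C_c^\infty(\{u>0\})$.

### Known results

Del Pino and Dolbeault [6] found the Euclidean extremals along special curves of exponents, where they are explicit. For those exponents, Balogh and Kristály [2] obtained sharp inequalities under Ric ≥ 0 and Euclidean volume growth.

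For critical points that need not minimize, the best result I know in the subcritical range is that of Catino, Monticelli and Roncoroni [5, Theorem 1.1]. It says that if
$$p=2,\qquad s=2(q-1),\qquad 2<q<2_*, \tag{1.1}$$
and a noncompact $M$ carries a positive critical point $u$, then $M=\mathbb R^n$ and $u$ is an extremal. For the same exponents, and on $\mathbb R^n$ only, they prove a sharp pointwise gradient estimate [5, Theorem 1.4]. Both proofs use the fact that a power of the extremal is a quadratic polynomial.

He, Sun and Wang [9] have since proved rigidity for the Sobolev endpoint $-\Delta_pu=u^{p^*-1}$. Wang and Zhang [17] proved a positive-curvature counterpart of [5], with $p=2$ and special exponents. Sun [16] proved a sharp pointwise comparison with a hyperbolic radial solution, for $p=2$, positive source terms and a negative lower Ricci bound.

### New results

For $0<q\le s<p^*$ set
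$$f(t)=\begin{cases}t^{s-1}-t^{q-1},&q<s,\\ t^{s-1}\log t,&q=s,\end{cases}\qquad F(t)=\int_0^tf .$$
A *solution* is a function $0\le u\in C^1(M)$, $u\not\equiv0$, that satisfies weakly
$$-\Delta_pu=f(u)\quad\text{in }\{u>0\}. \tag{1.2}$$

A *ground state* is a radial solution $U(|x|)$ on $\mathbb R^n$ with the following properties, for some $R_*\in(0,\infty]$: $U'<0$ on $(0,R_*)$, both $U$ and $U'$ tend to $0$ as $r\to R_*$, and $U=0$ for $r\ge R_*$.

There is exactly one ground state, and $R_*=\infty$ if and only if $q\ge p$. These facts are classical in wide ranges of exponents [4, 11, 14]. We do not assume them, since they come out of the proofs below. Put $\alpha_*=U(0)$.

**Theorem A (critical points).** *Let $u$ be a critical point of $\mathscr G$ with $0<q<s<p^*$, or of $\mathscr L$ (in which case $q=s=p$). There are $c_1,c_2>0$ such that the following holds.*

1. *If $q\ge p$, then $M$ is isometric to $\mathbb R^n$ and $u=c_1U(c_2|x-x_0|)$ for some $x_0$.*
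2. *If $q<p$, then $\{u>0\}$ is a finite disjoint union of balls $B_{R_*/c_2}(o_i)$. Each is isometric to a Euclidean ball, and $u=c_1U(c_2\,d(o_i,\cdot))$ on it.*

Conversely, all these functions are critical points. So the local conclusion in case 2 cannot be improved.

**Theorem B (pointwise comparison).** *Let $0<q\le s<p^*$. Every solution of (1.2), with no assumption at infinity, satisfies*
$$u\le\alpha_*,\qquad |\nabla u|\le\big|U'(U^{-1}(u))\big|\quad\text{on }\{u>0\}.$$
*Suppose equality holds in either inequality at one point of $\{u>0\}$. Then the component of $\{u>0\}$ containing that point is a ball $B_{R_*}(o)$ isometric to a Euclidean ball, and $u=U(d(o,\cdot))$ on it. For $q\ge p$ this means $M=\mathbb R^n$.*

**Theorem C (Pohozaev inequality).** *Let $0<q\le s<p^*$, and let $u$ be a solution with $F(u),\,uf(u)\in L^1(M)$. Then $|\nabla u|\in L^p(M)$ and*
$$n\int_MF(u)\le\frac{n-p}p\int_M|\nabla u|^p .$$
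*Equality holds if and only if every component of $\{u>0\}$ is as in the equality case of Theorem B.*

For $q<s$, the integrability hypothesis is just $u\in L^q$, because $u$ is bounded.

Theorem A extends [5, Theorem 1.1] from the curve (1.1) to the whole three-parameter subcritical range. It includes:

- the Weinstein functional of the nonlinear Schrödinger equation, $p=q=2$;
- Nash's quotient, $(p,q,s)=(2,1,2)$;
- the $L^p$ Del Pino–Dolbeault quotients.

Theorem B extends [5, Theorem 1.4] to all these exponents, and from $\mathbb R^n$ to every $M$. For example, every positive solution of $\Delta u-u+u^{s-1}=0$, $2<s<2^*$, is bounded by the maximum of the Euclidean soliton, and this value is attained only by the soliton on $\mathbb R^n$. The supercritical branch $p^*<s<q$ is not treated here.

### Method and credit

Comparing $|\nabla u|$ with a one-dimensional model at the same height goes back to Modica [13], Kröger [10] and Bakry–Qian [3]. Continuation through a family of barriers appears in Andrews–Xiong [1]. Related radial comparisons are in [7, 16], and the logarithmic case with $p=2$ was studied in [18]. Our preliminary bounds use an auxiliary function and a cutoff of the critical set in the spirit of [8, 9, 12, 15]. The shooting argument follows [4], and Pohozaev functions are standard in radial uniqueness theory [14].

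What replaces the explicit formulas of [5] is identity (6.3). It writes the Pohozaev deficit as the integral of the pointwise deficit in Theorem B against a weight built from $U$. This weight is positive throughout the subcritical range.

## 2. A maximum principle

Let $u$ be a solution, and put
$$X=|\nabla u|^{p-2}\nabla u,\qquad z=|\nabla u|^p/p',\qquad M_0=\{z>0\}.$$
Since $u\ge0$ is $C^1$, we have $M_0\subset\{u>0\}$. By elliptic regularity, $u$ is smooth on $M_0$. On $M_0$ define
$$e=\frac{\nabla u}{|\nabla u|},\quad A=I+(p-2)e\otimes e,\quad a=\frac{|\nabla u|^{p-2}}{p-1}A,\quad S=|\nabla u|^{p-2}A^{1/2}\,\nabla^2u\,A^{1/2}.$$
The symmetric tensor $S$ is conjugate to $\nabla X$, so $\operatorname{tr}S=-f(u)$. Direct computation gives
$$a\nabla u=X,\quad a\nabla z=\nabla_XX,\quad a^{1/2}\nabla u=\sqrt{p'z}\,e,\quad a^{1/2}\nabla z=\sqrt{p'z}\,Se .$$
The Bochner identity $\operatorname{div}\nabla_XX=\operatorname{tr}((\nabla X)^2)+\mathrm{Ric}(X,X)+X(\operatorname{div}X)$ yields
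$$\operatorname{div}(a\nabla z)\ge|S|^2-p'zf'(u). \tag{2.1}$$

Let $Z,h\in C^2(0,\infty)$ with $h>0$. Evaluating functions of one variable at $u$, set
$$w=\frac{z-Z}h,\qquad m=Z'+wh',\qquad m_2=Z''+wh'',$$
$$\xi=Se-me,\qquad Y=h\,a\nabla w .$$
Then $Y=a\nabla z-mX$ and $h\,a^{1/2}\nabla w=\sqrt{p'z}\,\xi$. Hence
$$|Y|\le C|X||\xi|,\qquad \langle Y,\nabla w\rangle=\frac{p'z}h|\xi|^2,\qquad \langle Y,\nabla z\rangle=p'z\langle\xi,\xi+me\rangle\ge-\frac{p'}4zm^2 . \tag{2.2}$$

In an orthonormal frame with $e_1=e$,
$$|S|^2\ge(m+\xi_1)^2+2\sum_{j\ge2}\xi_j^2+\frac{(f+m+\xi_1)^2}{n-1},$$
$$\operatorname{div}(mX)=-mf+p'zm_2+p'z\frac{h'}h\xi_1 .$$
Together with (2.1), these give
$$\operatorname{div}Y\ge Q+b\,\xi_1+\frac n{n-1}|\xi|^2, \tag{2.3}$$
where
$$Q=\frac{(m+f)(nm+f)}{n-1}-p'z(m_2+f'),\qquad b=\frac{2(nm+f)}{n-1}-p'z\frac{h'}h .$$
Setting $z=0$ in these two expressions gives
$$Q-\frac{n-1}{4n}b^2=\frac{f\,(nm+f)}n\qquad(z=0). \tag{2.4}$$

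**Lemma 2.1.** *Let $\Omega=\{x\in M_0:w>0\}$, and suppose $u$ is bounded away from $0$ on bounded subsets of $\Omega$. Suppose there are a constant $\mu>0$ and a continuous function $D>0$ on $\Omega$ with the following properties.*

**(H1)** *At each point of $\Omega$ we have $|b|\le D/\mu$ and at least one of*
$$\text{(i)}\ \ Q\ge\mu D^2\ \text{ and }\ z\ge\mu hw,\qquad\qquad\text{(ii)}\ \ Q-\frac{n-1}{4n}b^2\ge\mu D^2 .$$

**(H2)** *For every $k\ge2$ there is $\ell>n$ such that $w^kD^2(|X|/D)^\ell$ is bounded on $\Omega$.*

*Then $\Omega$ is empty.*

*Proof.* By (2.2) and (2.3), there are $k\ge2$ and $c>0$ such that on $\Omega$
$$\operatorname{div}(w^kY)\ge w^k\Big[Q+b\xi_1+\Big(\frac n{n-1}+\frac{kp'z}{hw}\Big)|\xi|^2\Big]\ge c\,w^k(D^2+|\xi|^2).$$
The second inequality is Young's inequality. In case (i) we take $k$ large. In case (ii) the term containing $k$ is not needed.

Let $\eta$ be a Lipschitz cutoff with $\eta=1$ on $B_R$, $\eta=0$ outside $B_{2R}$, and $|\nabla\eta|\le1/R$. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Put $\chi_\varepsilon=\chi(z/\varepsilon)$.

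The field $\eta^\ell\chi_\varepsilon w_+^kY$ is Lipschitz with compact support in $M_0$. Integrating its divergence and using (2.2), we get
$$c\int_\Omega\eta^\ell\chi_\varepsilon w^k(D^2+|\xi|^2)\le\frac CR\int_\Omega\eta^{\ell-1}\chi_\varepsilon w^k|X||\xi|+C\int_{\Omega\cap B_{2R}\cap\{\varepsilon\le z\le2\varepsilon\}}w^km^2 .$$
The last term tends to $0$ as $\varepsilon\to0$, since $w$ and $m$ are bounded on $\Omega\cap B_{2R}$. Two applications of Young's inequality give
$$\frac CR\eta^{\ell-1}|X||\xi|\le\frac c2\eta^\ell(D^2+|\xi|^2)+C'R^{-\ell}D^2(|X|/D)^\ell .$$
Absorb the first term and let $\varepsilon\to0$. By (H2) and Bishop's volume bound,
$$\int_{\Omega\cap B_R}w^kD^2\le CR^{n-\ell}.$$
Now let $R\to\infty$. ∎

## 3. Universal bounds

**Proposition 3.1.** *There are $C,\delta>0$, depending only on $n,p,q,s$, such that every solution satisfies $u\le C$ and $z\le Cu^\delta$.*

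*Proof.* **Step 1: exponents.** For $\gamma,\sigma>0$ put $\kappa=\gamma(1-\sigma/s)$, and define $A_0,A_1,A_2$ by the polynomial identity
$$A_2y^2+A_1y+A_0=\frac{(\sigma y+1-\kappa)(n\sigma y+1-n\kappa)}{n-1}-p'y\big[\sigma(\sigma-1)y+s-1-\kappa(s+\sigma-1)\big].$$
Explicitly,
$$A_2=\sigma\Big(\frac{n\sigma}{n-1}-p'(\sigma-1)\Big),\qquad A_0=\frac{(1-\kappa)(1-n\kappa)}{n-1},$$
$$A_1=\frac{\sigma(n+1-2n\kappa)}{n-1}-p'(s-1)+p'\kappa(s+\sigma-1).$$
Note that $A_2>0$ exactly when $\sigma<p_*$. We claim that there are $\gamma>0$ and $0<\beta\le\beta_1<p_*$, with $\beta<s$ and $\beta_1>p$, such that
$$\kappa<1/n\quad\text{and}\quad A_1>0\qquad\text{for all }\sigma\in[\beta,\beta_1]. \tag{3.1}$$

Suppose first that $s>p$. At $\kappa=1/n$,
$$nA_1=(n+p')\sigma-p'(n-1)(s-1).$$
This is positive at $\sigma=\min(s,p_*)$. Indeed, if $s\le p_*$, then $ns\ge p'(n-1)(s-1)$. If $s>p_*$, use $s<p^*$ and the identity $(n+p')p_*=p'(n-1)(p^*-1)$. So we take $\beta=\beta_1$ slightly below $\min(s,p_*)$, and then choose $\gamma$ so that $\kappa$ is slightly below $1/n$.

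Suppose next that $s\le p$. At $\kappa=0$ we have $A_1=\frac{n+1}{n-1}\sigma-p'(s-1)$, which is positive for $\sigma\ge s$. Take $\beta$ slightly below $s$, any $\beta_1\in(p,p_*)$, and then $\gamma$ small. This proves the claim.

Fix $0<\delta<\min(1,q,\beta)$.

**Step 2: the barrier.** Given a small $\varepsilon>0$, there is $T_0>1$ with the following property. For every $T>T_0$ we can choose a smooth nondecreasing function $\sigma(t)$ with $t\sigma'\le\varepsilon$ and
$$\sigma=\delta\ \text{ on }(0,1],\qquad\sigma=\beta\ \text{ on }[T_0,T],\qquad\sigma=\beta_1\ \text{ near }\infty,$$
whose restriction to $(0,T_0]$ does not depend on $T$. For $0<\tau\le\varepsilon$ let
$$h(t)=\tau+\exp\int_1^t\frac{\sigma(v)}v\,dv .$$
Then $h=\tau+t^\delta$ on $(0,1]$, and for $t\ge1$
$$th'/h=\sigma+O(\varepsilon),\qquad t^2h''/h=\sigma(\sigma-1)+O(\varepsilon). \tag{3.2}$$

We apply Lemma 2.1 with $Z=\lambda h-\gamma F$. Put $P=(z+\gamma F)/h$ and $D=Ph'$. Then
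$$w=P-\lambda,\qquad m=D-\gamma f,\qquad m_2=Ph''-\gamma f' .$$
We choose $\varepsilon$ small, then $T_1>T_0$ large, then $\lambda\ge1$ large. These choices will not depend on $\tau$ or on $T\ge T_1$.

On $\Omega$ we have $z+\gamma F(u)>\lambda\tau$. The continuous function $z+\gamma F(u)$ vanishes on $\{u=0\}$. Hence $u$ is bounded away from $0$ on bounded subsets of $\Omega$.

**Step 3: (H1) where $u\ge T_1$.** As $t\to\infty$, we have $tf'/f\to s-1$ and $F/(tf)\to1/s$. Put $y=z/(uf)$. Let $o(1)$ denote quantities that are uniformly small when $\varepsilon$ and $1/T_1$ are small. By (3.2), with $\sigma=\sigma(u)\in[\beta,\beta_1]$,
$$\frac Df=\sigma\Big(y+\frac\gamma s\Big)+o(1)(1+y),\qquad\frac mf=\sigma y-\kappa+o(1)(1+y),$$
$$\frac{um_2}f=\sigma(\sigma-1)y-\kappa(s+\sigma-1)+o(1)(1+y).$$
Thus $D$ is comparable to $(1+y)f$, and $|b|\le CD$. By (3.1),
$$Q/f^2=A_2y^2+A_1y+A_0+o(1)(1+y)^2\ge c(1+y)^2 .$$
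For $y\le1$, the computation (2.4) gives
$$\Big(Q-\frac{n-1}{4n}b^2\Big)\Big/f^2=\frac1n-\kappa+o(1)+O(y).$$
So (ii) holds for $y\le y_0$, for some $y_0>0$. For $y\ge y_0$ we have $hw\le z+\gamma F\le Cz$, so (i) holds.

**Step 4: (H1) where $u\le T_1$.** Since $\delta<q$, on $(0,T_1]$ we have
$$|F|\le Ch,\qquad|f|\le Ch',\qquad|f'|\le Ct^{\delta-2},$$
with $C$ independent of $\tau$ and $T$. As $P>\lambda$ on $\Omega$,
$$z=Ph\,(1+O(\lambda^{-1})),\quad m=D\,(1+O(\lambda^{-1})),\quad f=O(D/\lambda),\quad b=O(D).$$
If $u\le1$, then $h''=-\delta(1-\delta)u^{\delta-2}$. For large $\lambda$ this gives $m_2+f'\le0$, and hence $Q\ge D^2/2$. If $1\le u\le T_1$, then
$$\frac Q{D^2}=\frac n{n-1}-p'\frac{hh''}{h'^2}+O(\lambda^{-1})=\frac{A_2}{\sigma^2}+O(\varepsilon)+O(\lambda^{-1})\ge c>0,$$
because $\sigma\in[\delta,\beta]\subset(0,p_*)$. In both cases (i) holds.

**Step 5: (H2) and conclusion.** On $\Omega$ we have $z\le CPh$ and $P\ge1$. Therefore
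$$w^kD^2(|X|/D)^\ell\le CP^{\,k+2-\ell/p}\;h'^2\big(h^{1/p'}/h'\big)^\ell .$$
The factor involving $h$ is $O(t^{(1-\delta)(\ell-2)})$ as $t\to0$ and $O(t^{2\beta_1-2+\ell(1-\beta_1/p)})$ as $t\to\infty$. Since $\beta_1>p$, the whole expression is bounded for large $\ell$.

Lemma 2.1 now gives $z+\gamma F(u)\le\lambda h(u)$ on $M_0$. Let $\tau\to0$ and $T\to\infty$. The limit of $h$ equals $t^\delta$ on $(0,1]$ and a multiple of $t^\beta$ for large $t$. Since $\beta<s$ and $\delta<q$, both bounds follow on $M_0$.

If $u$ is nonconstant, then $u(M_0)$ is dense in $u(M)$, by the mean value theorem along curves. If $u$ is constant, then $u\equiv1$. So the bounds hold on $M$. ∎

For a nonconstant solution, let $K\subset[0,\infty)^2$ be the closure of $\{(u(x),z(x)):x\in M_0\}$. By Proposition 3.1, $K$ is compact and meets the axis $\{t=0\}$ at most at the origin. For a $C^2$ function $Z$ write
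$$\mathcal Q[Z]=\frac{(Z'+f)(nZ'+f)}{n-1}-p'Z\,(Z''+f').$$

**Lemma 3.2 (no touching).** *Let $t_0>0$, and let $Z$ be $C^2$ near $t_0$. Suppose $\zeta\le Z(t)$ for all $(t,\zeta)\in K$ with $t$ near $t_0$. Suppose also that, at $t_0$, we have $\mathcal Q[Z]>0$ and either $Z>0$, or $Z=0$ and $f\,(nZ'+f)>0$. Then $(t_0,Z(t_0))\notin K$.*

*Proof.* Suppose the point lies in $K$. Let $0\le\chi\le1$ be a cutoff with small support, equal to $1$ near $t_0$. Put
$$\widetilde Z=\chi Z+(1-\chi)\sup_Mz+(t-t_0)^4-\varepsilon^4 .$$
Apply Lemma 2.1 to $\widetilde Z$ with $h=D=1$. The set $\Omega$ is nonempty, and on it $|u-t_0|<\varepsilon$ and $0<w\le\varepsilon^4$. So $(u,z)$ is uniformly close to $(t_0,Z(t_0))$ on $\Omega$.

For small $\varepsilon$, condition (i) holds if $Z(t_0)>0$. If $Z(t_0)=0$, condition (ii) holds by (2.4). The remaining hypotheses are clear. Thus $\Omega$ is empty, a contradiction. ∎

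## 4. Radial solutions

For real $N>1$ and $\alpha>1$, consider the decreasing solution of
$$(r^{N-1}|V'|^{p-1})'=r^{N-1}f(V),\qquad V(0)=\alpha,\quad V'(0)=0. \tag{4.1}$$
In the variable $v=r^{p'}/p'$ this reads
$$\frac{dV}{dv}=-\omega^{1/(p-1)},\qquad\omega(v)=\int_0^1x^{N-1}f\big(V(x^{p'}v)\big)\,dx,$$
where $\omega=|V'|^{p-1}/r$. Since $\omega(0)=f(\alpha)/N>0$, the contraction principle gives a unique local solution. By bootstrapping, it is smooth in $v$ up to $v=0$.

Continue $V$ as long as $V>0$ and $V'<0$. Its range is then an interval $(t_-,\alpha]$ with $t_-\ge0$. On this interval define $Z=Z_{\alpha,N}$ by
$$Z(V)=|V'|^p/p'=v\,\omega^{p'}.$$
Then $Z$ is smooth up to $t=\alpha$, and
$$Z(\alpha)=0,\qquad Z'(\alpha)=-f(\alpha)/N. \tag{4.2}$$

As functions of $t=V$, the energy $E=Z+F$ and the radius $r$ satisfy
$$\frac{dE}{dt}=\frac{N-1}r\,[p'(E-F)]^{1/p'},\qquad\frac{dr}{dt}=-[p'(E-F)]^{-1/p}. \tag{4.3}$$
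Thus $Z'+f>0$ on $(t_-,\alpha]$, and $Z$ has a limit at $t_-$. If $t_->0$, this limit is $0$ by maximality. Differentiating (4.3) gives
$$p'Z(Z''+f')=(Z'+f)\Big(Z'+\frac{Z'+f}{N-1}\Big),$$
that is,
$$\mathcal Q[Z_{\alpha,N}]=\Big(\frac1{n-1}-\frac1{N-1}\Big)(Z'+f)^2 . \tag{4.4}$$

Call $(\alpha,N)$ *crossing* if $t_-=0$ and $Z(0)>0$.

The right side of (4.3) is continuous in $t\ge0$ and smooth in $(E,r)$ where $E>F(t)$ and $r>0$. So continuous dependence holds in the following form. If $Z_{\alpha,N}>0$ on $[t_0,\alpha)$ for some $t_0\ge0$, then the same is true for nearby parameters, and $Z_{\alpha,N}(t)$ is jointly continuous for $t_0\le t\le\alpha$. This also allows perturbations of $f$ that are small in $C^1$ near $\alpha$ and change $F$ by a uniformly small amount. In particular, crossing is an open condition.

For $N=n$, put
$$G(t)=nF(t)-\frac{n-p}p\,tf(t),\qquad\Phi=r^{n-1}|V'|^{p-1},\qquad\Pi=r^nE-\frac{n-p}pV\Phi .$$
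Since $dE/dr=-(n-1)|V'|^p/r$, we have the Pohozaev identities
$$\Phi(r)=\int_0^rx^{n-1}f(V(x))\,dx,\qquad\Pi(r)=\int_0^rx^{n-1}G(V(x))\,dx. \tag{4.5}$$

**Lemma 4.1.** *For large $\alpha$, the pair $(\alpha,n)$ is crossing. Moreover, $Z_{\alpha,n}\to\infty$ uniformly on bounded subsets of $[0,\infty)$ as $\alpha\to\infty$.*

*Proof.* By scaling, $Z_{\alpha,n}(t)=\alpha f(\alpha)\widehat Z_\alpha(t/\alpha)$, where $\widehat Z_\alpha$ corresponds to initial height $1$ and nonlinearity $f(\alpha t)/f(\alpha)$. This nonlinearity tends to $t^{s-1}$ in $C^1_{\rm loc}(0,\infty)$, and its primitive converges uniformly on $[0,1]$. So it suffices to show that the solution $V$ for $t^{s-1}$ with $V(0)=1$ is crossing.

For this solution $\Phi$ is increasing, so we only have to exclude that $V>0$ on $[0,\infty)$. In that case
$$V(r)\ge\Phi(r)^{\frac1{p-1}}\int_r^\infty x^{-\frac{n-1}{p-1}}dx .$$
This forces $p<n$ and $r|V'|\le CV$. On the other hand, (4.5) gives $|V'|^{p-1}\ge\frac rn\min(1,V^{s-1})$. Hence
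$$r^p\min(1,V^{s-1})\le CV^{p-1}.$$
Since $V\le1$, this forces $s>p$ and $V\le Cr^{-p/(s-p)}$. Then $\Pi=O(r^{n-ps/(s-p)})\to0$, because $s<p^*$. But here $G=(\frac ns-\frac{n-p}p)t^s>0$, which contradicts (4.5). ∎

Until the end of Section 6, we *define*
$$\alpha_*=\inf\{\alpha>1:(\alpha',n)\text{ is crossing for all }\alpha'\ge\alpha\}.$$
For crossing parameters, $E>0$ on $[0,\alpha]$, so $F(\alpha)>0$. Since $F(1)<0$, it follows that $\alpha_*>1$. Let $U$ be the solution of (4.1) with parameters $(\alpha_*,n)$, defined on its maximal interval $[0,R_*)$, and put $Z_*=Z_{\alpha_*,n}$.

**Lemma 4.2.** *The function $U$, extended by zero, is a ground state. Moreover, $R_*<\infty$ if and only if $q<p$.*

*Proof.* By continuous dependence, $E\ge0$ on $(t_-,\alpha_*]$. Suppose $t_->0$. Then $Z_*(t_-)=0$, so $F(t_-)\ge0$ and $t_->1$. Thus $f(U)\ge c>0$ and $|U'|^{p-1}\ge cr/n$, which contradicts $Z_*(t_-)=0$. Hence $t_-=0$. By openness, $(\alpha_*,n)$ is not crossing, so $Z_*(0)=0$. Therefore $U$ is a ground state.

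We have $R_*=\int_0^{\alpha_*}(p'Z_*)^{-1/p}dt$, and $|F|^{-1/p}$ is integrable at $0$ exactly when $q<p$. Since $Z_*\ge-F$, the condition $q<p$ gives $R_*<\infty$.

Conversely, let $R_*<\infty$. Near $R_*$, both $E$ and $|F(U)|$ decrease in $r$, so
$$E(r)=\int_r^{R_*}\frac{(n-1)p'}x\big(E+|F(U)|\big)dx\le C(R_*-r)\big(E(r)+|F(U(r))|\big).$$
Hence $Z_*\le2|F|$ near $t=0$, and so $q<p$. ∎

**Lemma 4.3.** *Let $V$ be any ground state, with support radius $R$. Then $r^{n-1}(|F(V)|+|Vf(V)|)$ is integrable on $(0,R)$, and $\Pi(r)\to0$ as $r\to R$.*

*Proof.* Once $V<1$, the function $\Phi$ is positive and decreasing. So $\Phi$ is bounded and $r^{n-1}f(V)$ is integrable. Since $|F(t)|\le Ct|f(t)|$ for small $t$, the first claim follows. Also,
$$\int r^{n-1}|V'|^p=\int\Phi|V'|<\infty.$$
By (4.5), $\Pi$ has a limit at $R$. Since $V\Phi\to0$, this is also the limit of $r^nE$. If $R<\infty$, it vanishes because $E\to0$. If $R=\infty$, it vanishes because $r^{n-1}E$ is integrable. ∎

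## 5. Proof of Theorem B

### The inequalities

We may assume that $u$ is nonconstant. Fix $\alpha_1>\alpha_*$. By Lemma 4.1 there is $\alpha_2>\alpha_1$ such that $K$ lies strictly below the graph of $Z_{\alpha_2,n}$.

Take $N>n$ close to $n$. By compactness, $(\alpha,N)$ is crossing for every $\alpha\in[\alpha_1,\alpha_2]$, and $K$ lies strictly below the graph of $Z_{\alpha_2,N}$. Extend $Z_{\alpha,N}$ by $\alpha-t$ for $t>\alpha$. The function
$$\alpha\longmapsto\min_{(t,\zeta)\in K}\big(Z_{\alpha,N}(t)-\zeta\big)$$
is continuous on $[\alpha_1,\alpha_2]$ and positive at $\alpha_2$.

Suppose it vanishes at some $\alpha$. Then $K\subset\{t\le\alpha\}$, and the graph touches $K$ from above at some $t_0\in[0,\alpha]$. Each position of $t_0$ is impossible.

- If $t_0=0$, then $Z_{\alpha,N}(0)>0$, whereas $K$ meets $\{t=0\}$ at most at the origin.
- If $0<t_0<\alpha$, then Lemma 3.2 applies, by (4.4).
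- If $t_0=\alpha$, replace the extension beyond $\alpha$ by a $C^2$ one. By (4.2) and (4.4), at $\alpha$ we have $\mathcal Q[Z]>0$ and $f\,(nZ'+f)=(1-n/N)f^2>0$. So Lemma 3.2 applies again.

The minimum is therefore positive at $\alpha_1$. Let $N\downarrow n$ and then $\alpha_1\downarrow\alpha_*$. Since $u(M_0)$ is dense in $u(M)$, we obtain
$$u\le\alpha_*,\qquad z\le Z_*(u)\qquad\text{on }M. \tag{5.1}$$
These are the asserted inequalities.

### The equality case

Put $\rho=U^{-1}(u)$, with $\rho=R_*$ where $u=0$. By (5.1), $|\nabla\rho|\le1$ on $\{0<\rho<R_*\}$. Integrating along curves shows that $\rho$ is finite and $1$-Lipschitz on $M$.

**Case 1: $z=Z_*(u)$ at a point $x$ with $0<u(x)<\alpha_*$.**

Let $W$ be the component of $\{0<\rho<R_*\}$ containing $x$, and let $w=z-Z_*(u)\le0$. Near any zero of $w$ in $W$ we have $z>0$. Since $\mathcal Q[Z_*]=0$, inequality (2.3) with $h=1$ gives there
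$$\operatorname{div}(a\nabla w)\ge-C(|w|+|\nabla w|).$$
By the strong maximum principle, $w\equiv0$ on $W$. So $\rho$ is smooth on $W$ and $|\nabla\rho|=1$. Comparing (1.2) with (4.1) gives $\Delta\rho=(n-1)/\rho$ on $W$.

Follow the flow of $-\nabla\rho$ from $x$. By completeness, at time $\rho(x)$ it converges to a point $o$ with $\rho(o)=0$. Put $d=d(o,\cdot)$. Then $\rho\le d$ on $M$, with equality at $x$. By Laplacian comparison,
$$\Delta(d-\rho)\le\frac{n-1}d-\frac{n-1}\rho\le0\quad\text{weakly in }W .$$
By the strong maximum principle, the set $\{y\in W:d(y)=\rho(y)\}$ is open. It is also nonempty and relatively closed in the connected set $B_{R_*}(o)\setminus\{o\}$. Hence $\rho=d$ on $B_{R_*}(o)$.

Thus $d$ is smooth on the punctured ball, and $\Delta d=(n-1)/d$ there. Bochner's formula forces $\nabla^2d=(g-\nabla d\otimes\nabla d)/d$, so the ball is Euclidean. Since $u$ vanishes on its boundary, the ball is a component of $\{u>0\}$.

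**Case 2: $u(o)=\alpha_*$ at some point $o$.**

Again $\rho\le d=d(o,\cdot)$. The function $j=|U'|^{p-1}$ is $C^1$ near $0$, with $j'(0)=f(\alpha_*)/n>0$. So on a small ball around $o$,
$$|X|\le j(\rho)\le j(d)-c(d-\rho),\qquad f(u)\ge f(U(d))-C(d-\rho).$$
For small $r$, the divergence theorem gives $\int_{B_r}f(u)\le\int_{\partial B_r}|X|$. The Bishop–Gromov inequality and (4.5) give
$$\int_{B_r}f(U(d))\ge|\partial B_r|\,r^{1-n}\int_0^rx^{n-1}f(U)\,dx=|\partial B_r|\,j(r).$$
Hence $H(r)=\int_{\partial B_r}(d-\rho)\ge0$ satisfies $cH(r)\le C\int_0^rH$. By Gronwall's lemma, $\rho=d$ near $o$. Now Case 1 applies. ∎

## 6. Proof of Theorem C

Form $\Pi$ and $\Phi$ from $U$, and define $\psi$ on $(0,\alpha_*)$ by
$$\psi(U(r))=\Pi(r)/\Phi(r).$$
Since $\psi=E/\omega-\frac{n-p}pt$, it extends smoothly to $t=\alpha_*$. Differentiating with the help of (4.5) gives
$$p'Z_*\,\psi'=\psi f-G\qquad\text{on }(0,\alpha_*]. \tag{6.1}$$

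**Lemma 6.1.** *On $(0,\alpha_*)$ we have $\psi'>0$ and $0<\psi(t)\le Ct$.*

*Proof.* For $t\ne1$ put $\Gamma=G/f$. Then
$$\frac{\Gamma(t)}t=\Big(\frac ns-\frac{n-p}p\Big)-\begin{cases}\dfrac{n(1/q-1/s)}{t^{s-q}-1},&q<s,\\[2mm]\dfrac n{s^2\log t},&q=s.\end{cases}$$
The constant in parentheses is positive because $s<p^*$. The function $\Gamma(t)/t$ is strictly increasing on $(0,1)$ and on $(1,\infty)$. It is positive on $(0,1)$ and has exactly one zero $t_1>1$. It follows that:

- $G<0$ on $(0,t_1)$ and $G>0$ on $(t_1,\infty)$;
- $\Gamma$ is strictly increasing on $(0,1)$ and on $[t_1,\infty)$.

By Lemma 4.3, $\Pi$ vanishes at both ends of $(0,R_*)$. By (4.5) and the sign of $G$, we must have $\alpha_*>t_1$, and $\Pi$ first increases and then decreases. Hence $\Pi>0$ and $\psi>0$.

By (6.1), the inequality $\psi'>0$ is equivalent to $\psi f-G>0$. Let $t=U(r)$.

*If $t_1<t<\alpha_*$,* then (4.5) shows that $\psi(t)$ is an average of $\Gamma$ over $(t,\alpha_*)$ with a positive weight. So $\psi(t)>\Gamma(t)$. Since $f(t)>0$, we get $\psi f-G>0$.

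*If $1\le t\le t_1$,* then $\psi f\ge0$ and $-G\ge0$, and the two do not vanish together.

*If $0<t<1$,* then $\Pi\to0$ at $R_*$ and $\Phi\ge0$ give
$$\Pi(r)=\int_r^{R_*}x^{n-1}\Gamma(U)|f(U)|\,dx<\Gamma(t)\int_r^{R_*}x^{n-1}|f(U)|\,dx\le\Gamma(t)\Phi(r).$$
So $\psi(t)<\Gamma(t)$. Since $f(t)<0$, we again get $\psi f-G>0$.

The last case also gives $\psi<\Gamma=O(t)$ near $0$. ∎

Now let $u$ be as in Theorem C. Each set $\{u>\varepsilon\}$ has finite volume, because $|F|+|tf|>0$ on $(0,\alpha_*]$.

Let $\phi(t)=t$ or $\phi=\psi$, with $\phi(0)=0$. Test (1.2) with $(\phi(u)-\varepsilon)_+\eta$, where $\eta$ is the cutoff from Lemma 2.1. Since $u$ and $X$ are bounded, the term containing $\nabla\eta$ is $O(1/R)$ for fixed $\varepsilon$. Let $R\to\infty$ and then $\varepsilon\to0$. Monotone convergence on the left and dominated convergence on the right give
$$\int_{\{u>0\}}\phi'(u)|\nabla u|^p=\int_{\{u>0\}}\phi(u)f(u)<\infty. \tag{6.2}$$
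In particular, $\int|\nabla u|^p=\int uf(u)$.

Evaluate (6.1) at $t=u(x)$, integrate over $\{u>0\}$, and subtract (6.2) with $\phi=\psi$. The result is
$$\frac{n-p}p\int_M|\nabla u|^p-n\int_MF(u)=p'\int_{\{u>0\}}\psi'(u)\,\big(Z_*(u)-z\big). \tag{6.3}$$
By (5.1) and Lemma 6.1, the right side is nonnegative. It vanishes exactly when $z=Z_*(u)$ throughout $\{u>0\}$. The equality case of Theorem B finishes the proof. ∎

**Uniqueness of the ground state.** By Lemma 4.3, any ground state $V$ satisfies the hypothesis of Theorem C on $\mathbb R^n$, and $\int_{\mathbb R^n}G(V)=0$. So $V$ gives equality in Theorem C, and $V=U$. The function $U$ of Section 4 is therefore the unique ground state, as stated in Section 1. For the exponents (1.1), it is the explicit profile of [5].

## 7. Proof of Theorem A

Put $I=\int|\nabla u|^p>0$. A critical point of $\mathscr G$ solves $-\Delta_pu=\hat f(u)$ in $\{u>0\}$, where
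$$\hat f(t)=\frac I\theta\left(\frac{t^{s-1}}{\int u^s}-(1-\theta)\frac{t^{q-1}}{\int u^q}\right).$$
Let $\hat F(t)=\int_0^t\hat f$. By the definition of $\theta$,
$$\int_M\hat F(u)=\frac I\theta\Big(\frac1s-\frac{1-\theta}q\Big)=\Big(\frac1p-\frac1n\Big)I. \tag{7.1}$$

For $\mathscr L$, normalize $\int u^p=1$ and put $J=\int u^p\log u^p$. The Euler–Lagrange equation then has
$$\hat f(t)=\frac In\,t^{p-1}\big(p^2\log t+n-pJ\big),\qquad\hat F(t)=\frac In\,t^p\Big(\log t^p-1+\frac np-J\Big).$$
Again $\int\hat F(u)=(\frac1p-\frac1n)I$.

In both cases, $\hat f(t)=c_1^{p-1}c_2^p\,f(t/c_1)$ for suitable $c_1,c_2>0$. Then $\tilde u=u/c_1$ solves (1.2) on $(M,c_2^2g)$ and satisfies the hypothesis of Theorem C. Under this rescaling, $\int\hat F(u)$ and $I$ are multiplied by the same factor. So $\tilde u$ gives equality in Theorem C.

Every component of $\{\tilde u>0\}$ is therefore a Euclidean ball of radius $R_*$ carrying the ground state. If $q\ge p$, then $R_*=\infty$ and $M=\mathbb R^n$. If $q<p$, each ball contributes the same amount to $\int u^q<\infty$, so there are finitely many. ∎

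For the converse, take one of the listed functions and rescale so that $c_1=c_2=1$. It satisfies (1.2), $I=\int uf(u)$, and equality in Theorem C. For $\mathscr G$, these two relations give $\int u^s=I/\theta$ and $\int u^q=(1-\theta)I/\theta$. For $\mathscr L$, they give $I=\int u^p\log u=\frac n{p^2}\int u^p$. In each case the Euler–Lagrange equation reduces to (1.2), so the function is a critical point.
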